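\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Rk}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cL}{\mathcal L}
\newcommand{\Kf}{K^{\rm far}}
\newcommand{\Km}{K^{\rm mid}}
\newcommand{\Kn}{K^{\rm near}}
\newcommand{\hKf}{\widehat K^{\rm far}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} #2.\par\smallskip}

\title{The mean field limit on polynomial time scales\\ for stable two dimensional Coulomb plasmas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
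We study $N$ classical particles on the torus $\T^d$, $d\ge2$, in the mean field scaling, with a force which may be as singular as $|x|^{-\alpha}$, $\alpha<\frac d2+\frac1{10}$. The main example is the two dimensional Coulomb force, of either sign. There is no cutoff and no noise. The particles are drawn independently from a smooth homogeneous equilibrium which satisfies the Penrose stability condition. We prove that chaos is propagated up to a time $N^c$, $c>0$. On the whole of this interval the empirical measure stays within $\sqrt{\log N/N}$ of the equilibrium, and its fluctuations follow the linearized Vlasov equation. To our knowledge, a polynomial lifetime for equilibria other than the Maxwellian was known only for smooth forces. The proof rests on an explicit solution of the Liouville equation up to an error which is small in total variation.
\end{abstract}

\section{Introduction}

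\subsection{Setting of the problem}

Let $d\ge2$, and give $\T^d=(\R/2\pi\Z)^d$ its normalized measure. We study the Newton system
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad z_i=(x_i,v_i)\in\T^d\times\R^d,\quad 1\le i\le N,
\end{equation}
where the force $K$ is odd. As $N\to\infty$, the empirical measure $\mu_N(t)=\frac1N\sum_i\delta_{z_i(t)}$ is expected to follow the Vlasov equation
\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf+\Big(K\star\int f\,dv\Big)\cdot\nabla_vf=0.
\end{equation}
When $K=\pm\nabla\Delta^{-1}(\delta_0-1)$, this is the Vlasov--Poisson system. Every probability density $f(v)$ is a steady state of \eqref{vlasov}. Unless it is a Maxwellian, it does not come from a Gibbs state of \eqref{newton}. Plasma physics nevertheless relies on the principle that the particles remain near such a state for a very long time if it is linearly stable. Our aim is to prove this for point charges.

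For smooth $K$, the mean field limit is due to Braun and Hepp \cite{BH} and Dobrushin \cite{Do}. The error grows exponentially, so that these results stop at times of order $\log N$. Han-Kwan and Nguyen \cite{HN} showed that this is sharp near unstable equilibria. For smooth forces and a class of stable homogeneous equilibria, Caglioti and Rousset \cite{CR1,CR2} reached the time $N^{1/8}$. The onset of collisional relaxation, which should take place at times of order $N$, was analysed by Duerinckx \cite{Du} and by Duerinckx and Saint-Raymond \cite{DS}, again for smooth forces.

For singular $K$ the limit is already delicate on bounded time intervals. Hauray and Jabin \cite{HJ} treated forces $|x|^{-\alpha}$ with $\alpha<1$, and Jabin and Wang \cite{JW} bounded forces. Lazarovici and Pickl \cite{LP} treated the Coulomb force with a cutoff depending on $N$. Bresch, Duerinckx and Jabin \cite{BDJ} covered square integrable forces, a class which just misses the planar Coulomb force. We also refer to the recent preprint \cite{New} for the three dimensional Newtonian force, and to Duerinckx and Jabin \cite{DJ} for singular forces in a perturbative regime around the Gibbs state.

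We are not aware of any result which goes beyond logarithmic times for \eqref{newton} with a singular force near an equilibrium other than the Maxwellian. Two difficulties meet in this problem. Close encounters make individual trajectories unstable, so that one cannot follow them. Moreover, the initial law is exponentially far from the Gibbs measures, and Liouville's theorem gives no direct bound on the probability of a close encounter at a later time.

\subsection{Statement of the results}

We write $e_k(x)=e^{ik\cdot x}$ and $K=\sum_k\widehat K(k)e_k$, and make the following assumptions.

\medskip
\noindent(A1) $K:\T^d\setminus\{0\}\to\R^d$ is odd and smooth, and for some $\alpha<\frac d2+\frac1{10}$,
\[
|\nabla^jK(x)|\le C_j|x|^{-\alpha-j}\qquad\text{for all } j\ge0.
\]
(A2) $f=f(v)$ is a probability density in the Schwartz class, and for every $\theta\in(0,1)$,
\[
|\nabla f|+|\nabla^2f|\le C_\theta f^{1-\theta}.
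\]
(A3) There is $\kappa>0$ such that $|D(k,\lambda)|\ge\kappa$ for all $k\in\Z^d\setminus\{0\}$ and ${\rm Re}\,\lambda\ge0$, where
\[
D(k,\lambda)=1-\int_0^\infty e^{-\lambda t}\,\Gamma_k(t)\,dt,\qquad \Gamma_k(t)=\widehat K(k)\cdot\int e^{itk\cdot v}\nabla f(v)\,dv .
\]

The planar Coulomb force satisfies (A1) with $\alpha=1$. Assumption (A2) holds for finite mixtures of Gaussians and for the usual compactly supported bump functions. Assumption (A3) is the linear stability condition of Penrose \cite{Pe}, see also \cite{MV}. For the repulsive Coulomb force it holds for all positive, radially decreasing profiles. No monotonicity of $f$ is required below.

The initial data are independent with law $f(v)\,dx\,dv$. We denote by $\PP$, $\E$ and $\|\cdot\|_p$ the probability, the expectation and the $L^p$ norm for the measure $f^{\otimes N}$, and set $Z=(z_1,\dots,z_N)$. Let $F_{N,n}(t)$ be the law of $(z_1,\dots,z_n)(t)$, restricted to the event that the solution exists up to time $t$.

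\begin{proposition}[Long time propagation of chaos]\label{prop}
Assume (A1), (A2), (A3). There is $c=c(d,\alpha)>0$ such that the following holds for large $N$. With probability at least $1-N^{-c}$, the solution of \eqref{newton} exists without collision on $[0,N^c]$. Moreover,
\begin{equation}\label{chaos}
\sup_{0\le t\le N^c}\|F_{N,n}(t)-f^{\otimes n}\|_{L^1}\le N^{-c}\qquad\text{for all } n\le N^{1/4}.
\end{equation}
\end{proposition}

The same construction describes the empirical measure at the scale of its fluctuations. Set
\[
\xi(\varphi)=\frac1{\sqrt N}\sum_{i=1}^N\Big(\varphi(z_i)-\int\varphi f\,dz\Big),\qquad
\xi_t(\varphi)=\xi(\varphi)(Z(t))=\sqrt N\,\la\mu_N(t)-f,\varphi\ra .
\]
The Vlasov equation linearized at $f$ acts on test functions through the operator
\begin{equation}\label{defA}
A\varphi(z)=v\cdot\nabla_x\varphi(z)+\int K(x'-x)\cdot\nabla_v\varphi(z')f(v')\,dz'.
\end{equation}

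\begin{theorem}[Long time mean field limit and fluctuations]\label{th}
Assume (A1), (A2), (A3). There is $c=c(d,\alpha)>0$ such that the following holds.

i) Let $\varphi\in C^\infty_c(\T^d\times\R^d)$. There is a constant $C$ such that for large $N$, with probability at least $1-N^{-c}$, the solution of \eqref{newton} exists on $[0,N^c]$ and
\begin{align}
\sup_{0\le t\le N^c}|\la\mu_N(t)-f,\varphi\ra|&\le C\sqrt{\frac{\log N}N},\label{lln}\\
\sup_{0\le t\le N^c}|\xi_t(\varphi)-\xi_0(e^{tA}\varphi)|&\le N^{-c}.\label{clt}
\end{align}

ii) Let $k\neq0$, and let $t_N\to\infty$ with $t_N\le N^c$. Then the density mode $N^{-1/2}\sum_je^{ik\cdot x_j(t_N)}$ converges in law to a rotation invariant complex Gaussian variable of variance
\begin{equation}\label{rostoker}
\int_{\R^d}\frac{f(v)}{|D(k,ik\cdot v)|^2}\,dv .
\end{equation}
\end{theorem}

\begin{Rk}
In \eqref{clt}, $\xi_0(e^{tA}\varphi)$ is a normalized sum of independent, uniformly bounded variables. Thus \eqref{clt} extends the central limit theorem of \cite{BH}, at stable equilibria, to singular forces and polynomial times. Formula \eqref{rostoker} is the fluctuation spectrum predicted by Rostoker \cite{Ro} for a stable plasma out of thermal equilibrium.
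\end{Rk}

\begin{Rk}
The exponent $c$ is small, and we do not reach the expected relaxation time $N$. In dimension three, (A1) allows $\alpha<8/5$, which does not include the Coulomb force.
\end{Rk}

We construct an explicit weight $g_t$ such that $g_tf^{\otimes N}$ solves the Liouville equation up to a small error in $L^1$. The flow preserves volume, so this error is never amplified, and no stability of trajectories is needed. The weight has two factors. The first is built from the linearized flow and carries the long range correlations. It is far from $1$, but it hardly changes when a few particles are moved. This restores the control of close encounters. The second factor is close to $1$ and removes the singular part of the force.

Comparing the $N$ particle law with a product law, possibly tilted by a pair interaction, is the point of view of \cite{JW,BJW}, where the comparison is made in relative entropy. Our second factor is a truncated form of the pair correlation of Bogoliubov \cite{Bo}, obtained by integrating the force along free flight. Short time averages of singular forces also appear in \cite{HJ}.

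\section{Long time propagation of chaos}

In this section we construct the approximate solution and prove Proposition \ref{prop}.

\subsection{Scales and notation}

We may increase $\alpha$, and so we assume
\[
\alpha=\frac d2+\beta,\qquad 0<\beta<\frac1{10},\qquad\text{and set}\qquad \sigma=\frac1{10}-\beta,\qquad\eta=\frac\sigma d .
\]
In particular $\alpha>1$, $d-\alpha\ge9/10$ and $\eta\le1/20$. Let $T=N^c$. We choose dyadic lengths $\varrho,\ell$, a level $\Lambda$ and an even integer $p$ such that
\begin{equation}\label{scales}
\varrho^\sigma\asymp T^{-3},\qquad \ell^{d-\alpha}\asymp N^{-1-\eta},\qquad \Lambda=T^3\varrho^{-2\beta},\qquad 2\Lambda T+2\le p\le2\Lambda T+4 .
\end{equation}
Thus $\varrho^{-1}$, $\Lambda$ and $p$ are comparable to powers of $T$ with exponents independent of $c$.

We write $X\lesssim Y$ if $X\le C_\theta N^\theta Y$ for every $\theta>0$. A quantity is called \emph{negligible} if it is $O(T^CN^{-1/C})$ for some $C=C(d,\alpha)$. Only finitely many such bounds occur. We fix $c$ so small that all of them are $O(T^{-6})$, that $2p\le N$ and that $\ell<\varrho$. Throughout, $N$ is large.

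\medskip
\noindent{\it Splitting of the force.} Let $\chi:\R_+\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set $\chi_r(x)=\chi(|x|/r)$. We first work with the smooth force $K^N=K(1-\chi_{N^{-4}})$. Its flow is global and preserves volume, and its generator is
\[
\cL=\sum_iv_i\cdot\nabla_{x_i}+\frac1N\sum_{i\ne j}K^N(x_i-x_j)\cdot\nabla_{v_i}.
\]
We shall show that with high probability this flow coincides with that of \eqref{newton}. Write $K^N=\Kf+\Km+\Kn$, where
\[
\Kf=K(1-\chi_\varrho),\qquad \Km=\sum_{\ell<r\le\varrho}K_r,\qquad K_r=K(\chi_r-\chi_{r/2}),
\]
and $r$ is dyadic. Set also $K_*=\Kf+\Km=K(1-\chi_\ell)$. All these kernels are odd, hence have mean zero. Since $\ell^{-\alpha}\asymp N^{1+\eta}\ell^{-2\beta}$ and $\ell^{-2\beta}\le CN^{7/30}$, we have
\begin{equation}\label{Kbounds}
\begin{gathered}
\|\Kn\|_{L^1}+\|K-K_*\|_{L^1}\le CN^{-1-\eta},\qquad \|K_*\|_{L^2}\le C\ell^{-\beta}\le CN^{3/10},\\
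\|K_*\|_{L^\infty}\le CN^{1+\eta}\ell^{-2\beta}\le CN^{13/10}.
\end{gathered}
\end{equation}
By (A1), $|\widehat K_r(k)|\le C_jr^{d-\alpha}\la rk\ra^{-j}$ for all $j$. Summing over $r$ gives $|\widehat K(k)|\le C\la k\ra^{\alpha-d}$ and $|\hKf(k)|\le C_j\la k\ra^{\alpha-d}\la\varrho k\ra^{-j}$. Hence
\begin{equation}\label{Kfourier}
\sum_k|\hKf(k)|\big(|\hKf(k)|+|\widehat K(k)|\big)\le C\varrho^{-2\beta},\qquad \sum_k\la k\ra|\hKf(k)|\le C\varrho^{-\alpha-1}.
\end{equation}

\noindent{\it Truncation in velocity.} Let $\psi=\nabla f/f$ and $\zeta=\chi(N^{-4}/f)$, both set to $0$ where $f=0$. On the support of $\zeta$ we have $f\ge N^{-4}/2$. By (A2),
\begin{equation}\label{zeta}
\|\zeta\|_{W^{1,\infty}}+\|\zeta\psi\|_{W^{1,\infty}}+\sup_{{\rm supp}\,\zeta}|v|\lesssim1,\qquad
\int(1-\zeta)(f+|\nabla f|)\le C\int_{f\le N^{-4}}f^{3/4}\le\frac C{N^2}.
\end{equation}

\noindent{\it Sums over particles.} For a function $h$ of $m\le3$ phase space variables, $\Sigma h$ is the sum of $h(z_{i_1},\dots,z_{i_m})$ over all $m$-tuples of distinct indices. We denote by $\E_a$ the integration of the $a$-th variable against $f\,dz$, and set $\E_J=\prod_{a\in J}\E_a$ and $\pi=\prod_{a=1}^m(1-\E_a)$. When $m=2$ we use the norm
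\[
\|h\|_*=\sup_{x_2,v_1,v_2}\|h\|_{L^2(dx_1)}+\sup_{x_1,v_1,v_2}\|h\|_{L^2(dx_2)} .
\]

\subsection{The linearized flow and moment estimates}

The operator $A$ preserves each Fourier mode in $x$:
\[
A(e_k\phi)=e_k\Big(ik\cdot v\,\phi+\widehat K(k)\cdot\int\phi\nabla f\Big).
\]
For $t\in\R$ and bounded $\phi$, we therefore have $e^{tA}(e_k\phi)=e_k\phi_t$, where
\begin{equation}\label{duhamel}
\phi_t(v)=e^{itk\cdot v}\phi(v)+\int_0^te^{i(t-s)k\cdot v}\gamma(s)\,ds
\end{equation}
and $\gamma$ solves the Volterra equation
\begin{equation}\label{volterra}
\gamma(t)=\gamma_0(t)+\int_0^t\Gamma_k(t-s)\gamma(s)\,ds,\qquad \gamma_0(t)=\widehat K(k)\cdot\int e^{itk\cdot v}\phi\nabla f\,dv .
\end{equation}
The following standard lemma is the only place where stability enters.

\begin{lemma}[Linearized flow]\label{lin}
Uniformly in $k\in\Z^d$ and $t\in\R$,
\begin{equation}\label{lin1}
\|\phi_t-e^{itk\cdot v}\phi\|_{L^\infty}\le C|t||\widehat K(k)|\|\phi\|_{L^\infty},\qquad
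\|\phi_t\|_{W^{1,\infty}}\le C\la k\ra\la t\ra^2\|\phi\|_{W^{1,\infty}} .
\end{equation}
Moreover $\|\gamma\|_{L^1(\R_+)}+\sup_{t\ge0}\|\phi_t\|_{L^\infty}\le C\|\phi\|_{W^{2,\infty}}$.
\end{lemma}

\begin{proof}
If $k=0$, then $\gamma=0$. Let $k\ne0$ and $t>0$. The restriction of $\gamma$ to $[0,t]$ is unchanged if the source is replaced by $\gamma_0{\bf 1}_{[0,t]}$. After a Laplace transform, solving \eqref{volterra} amounts to dividing by $D(k,\cdot)$. By (A3) and the Paley--Wiener theorem,
\begin{equation}\label{PW}
\|\gamma\|_{L^2(0,t)}\le\kappa^{-1}\|\gamma_0\|_{L^2(0,t)},
\end{equation}
whatever the source is. Hence $\int_0^t|\gamma|\le Ct|\widehat K(k)|\|\phi\|_{L^\infty}$. Negative times are treated in the same way, because $-\Gamma_k(-t)=\Gamma_{-k}(t)$. Now \eqref{lin1} follows from \eqref{duhamel}.

Integration by parts in $v$ gives $|\gamma_0(t)|\le C\la t\ra^{-2}\|\phi\|_{W^{2,\infty}}$ and $|\Gamma_k(t)|\le C\la t\ra^{-3}$. The function $t\gamma$ solves \eqref{volterra} with source $t\gamma_0+(t\Gamma_k)\star\gamma$. Applying \eqref{PW} twice, we get $\|\la t\ra\gamma\|_{L^2(\R_+)}\le C\|\phi\|_{W^{2,\infty}}$, which gives the last assertion.
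\end{proof}

The next lemma is a simple form of the moment inequalities for $U$-statistics \cite{PG,GLZ}. We include the proof, since the dependence on the exponent matters.

\begin{lemma}[Moments of centered sums]\label{mom}
Let $h$ be a bounded function of $m\le3$ variables and let $q\le N$ be an even integer. Then
\begin{equation}\label{mom0}
\|\Sigma\pi h\|_q\le Cq^{m/2}\Big(\sum_{J\subset\{1,\dots,m\}}q^{|J|}N^{m-|J|}\big\|\E_{J^c}|h|^2\big\|_{L^\infty}\Big)^{1/2}.
\end{equation}
In particular, for $m=1$ and $m=2$ respectively,
\begin{equation}\label{mom2}
\|\xi(h)\|_q\le C\sqrt q\,\|h\|_{L^\infty},\qquad \|N^{-1}\Sigma\pi h\|_q\le Cq\|h\|_*+Cq^2N^{-1}\|h\|_{L^\infty}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $h$ is real. Let $Z'$ be an independent copy of $Z$. For a tuple $I=(i_1,\dots,i_m)$ of distinct indices, let $\Delta_I$ be the integral of $h$ against $\bigotimes_a(\delta_{z_{i_a}}-\delta_{z'_{i_a}})$. Then $\Sigma\pi h$ is the conditional expectation of $\sum_I\Delta_I$ given $Z$. By exchanging $z_i$ and $z_i'$, we see that $\sum_I\Delta_I$ has the same law as $\sum_I\epsilon_{i_1}\cdots\epsilon_{i_m}\Delta_I$, where the $\epsilon_i$ are independent random signs.

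Bonami's inequality \cite[Theorem 9.21]{OD} states that the $L^q$ norm of a polynomial of degree $m$ in independent signs is at most $(q-1)^{m/2}$ times its $L^2$ norm. Therefore
\[
\|\Sigma\pi h\|_q\le Cq^{m/2}\Big\|\sum_I\Delta_I^2\Big\|_{q/2}^{1/2}\le Cq^{m/2}\|W\|_{q/2}^{1/2},
\]
where $W$ is the sum of $h^2$ over all $m$-tuples of distinct points among the $2N$ points of $(Z,Z')$.

Let $j<q/2$. Each term in the expansion of $W^j$ is nonnegative and involves at most $mq$ points. The conditional expectation of $W$ given these points is at most
\[
B=\sum_J(mq)^{|J|}(2N)^{m-|J|}\|\E_{J^c}h^2\|_{L^\infty}.
\]
Hence $\E W^{j+1}\le B\,\E W^j$, and $\|W\|_{q/2}\le B$.
\end{proof}

As a consequence, linear statistics almost follow the linearized flow. Set
\[
S=N^{-1}\Sigma|\Kn(x_1-x_2)| .
\]

\begin{lemma}[Linear statistics]\label{stat}
Let $\varphi$ be a $C^1$ function, bounded together with its gradient. Then $R(\varphi)=\cL\xi(\varphi)-\xi(A\varphi)$ can be written as $R_1+R_2$ with
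\[
\|R_1\|_{2p}\le Cp^2N^{-1/5}\|\nabla_v\varphi\|_{L^\infty},\qquad |R_2|\le N^{-1/2}S\,\|\nabla_v\varphi\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
Let $h=\nabla_v\varphi(z_1)\cdot K_*(x_1-x_2)$ and $R_2=N^{-3/2}\Sigma\,\nabla_v\varphi(z_1)\cdot\Kn(x_1-x_2)$. Since $\E_2h=0$, we have $h=\pi h+\E_1h$. Thus
\[
\cL\xi(\varphi)=\xi(v\cdot\nabla_x\varphi)+\frac{N-1}N\,\xi(\E_1h)+N^{-3/2}\Sigma\pi h+R_2 .
\]
The function $\E_1h$ is the integral term of \eqref{defA} with $K_*$ in place of $K$. By \eqref{Kbounds}, the first two terms differ from $\xi(A\varphi)$ by at most $CN^{-1/2}\|\nabla_v\varphi\|_{L^\infty}$. The third term is bounded by \eqref{mom2} and \eqref{Kbounds}.
\end{proof}

\subsection{Construction of the approximate solution}

The product law fails to be invariant because
\begin{equation}\label{source}
\cL f^{\otimes N}=f^{\otimes N}\,N^{-1}\Sigma\,K^N(x_1-x_2)\cdot\psi(v_1)=f^{\otimes N}\big(U^{\rm far}+U^{\rm mid}+U^{\rm rem}\big).
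\end{equation}
Here $U^{\rm far}=N^{-1}\Sigma\,\Kf(x_1-x_2)\cdot(\zeta\psi)(v_1)\zeta(v_2)$, the term $U^{\rm mid}$ is defined likewise with $\Km$, and $U^{\rm rem}=N^{-1}\Sigma h^{\rm rem}$ is what remains. By \eqref{Kbounds} and \eqref{zeta},
\begin{equation}\label{rem}
\E|h^{\rm rem}(z_1,z_2)|\le CN^{-1-\eta}.
\end{equation}

To cancel $U^{\rm far}$, we set, for $s,t\in[0,T]$,
\begin{equation}\label{defq}
q_s(t,Z)=\sum_{k\ne0}\hKf(k)\cdot\xi\big(e^{(s-t)A}(e_k\zeta\psi)\big)\,\xi\big(e^{(s-t)A}(e_{-k}\zeta)\big).
\end{equation}
This is a real function, and $q_t(t,\cdot)=U^{\rm far}$ because $\Kf(0)=0$. It is the value of $U^{\rm far}$ at time $s$ which the linearized flow predicts from the configuration at time $t$.

To cancel $U^{\rm mid}$, write $y=x_1-x_2$, $u=v_1-v_2$, and
\[
a_r=\tfrac12K_r(y)\cdot\Psi(v_1,v_2),\qquad \Psi=(\zeta\psi)(v_1)\zeta(v_2)-\zeta(v_1)(\zeta\psi)(v_2),
\]
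so that $U^{\rm mid}=N^{-1}\sum_r\Sigma a_r$. We integrate $a_r$ along free flight during the time $\tau_r=r^{2/5}$:
\[
b_r=-\int_0^{\tau_r}\Big(1-\frac s{\tau_r}\Big)a_r(y-su,v_1,v_2)\,ds,\qquad
\tilde a_r=\frac1{\tau_r}\int_0^{\tau_r}a_r(y-su,v_1,v_2)\,ds .
\]
An integration by parts in $s$ gives
\begin{equation}\label{hom}
u\cdot\nabla_yb_r+a_r=\tilde a_r .
\end{equation}
Let $b=\sum_{\ell<r\le\varrho}b_r$, $\tilde a=\sum_{\ell<r\le\varrho}\tilde a_r$ and $Q=N^{-1}\Sigma b$. The kernels $b$ and $\tilde a$ are symmetric in $(z_1,z_2)$, and have mean zero in $y$ for all $(v_1,v_2)$.

\begin{lemma}[The short range corrector]\label{cor}
We have
\begin{gather}
\|b\|_*+\|\tilde a\|_*\lesssim p^{-1}T^{-5},\qquad \|\nabla_{v_1}b\|_*\lesssim1,\qquad \sup_{v_1,v_2}\int|\nabla_{v_1}b|\,|y|^{-\alpha}dy\lesssim T^{-6},\label{cor1}\\
\|b\|_{L^\infty}+\|\tilde a\|_{L^\infty}+\|\nabla_{v_1}b\|_{L^\infty}\lesssim N^{1+\eta}\ell^{2/5-2\beta}\le CN^{1-\eta}.\label{cor2}
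\end{gather}
Consequently $\|Q\|_p+\|N^{-1}\Sigma\tilde a\|_p\lesssim T^{-5}$.
\end{lemma}

\begin{proof}
By \eqref{zeta} we have $|\nabla\Psi|\lesssim1$, and $|u|\lesssim1$ on the support of $\Psi$. Since $\Psi$ vanishes when $u=0$, we also have $|\Psi|\lesssim|u|$. The segment $[0,\tau_ru]$ has length $\lesssim\varrho^{2/5}$, so it does not wind around the torus. Let $\mathcal T_r$ be its $2r$-neighbourhood. Since $1<\alpha<d$,
\[
|\mathcal T_r|\lesssim r^{d-1}\tau_r=r^{d-3/5},\qquad \int_{\mathcal T_r}|y|^{-\alpha}dy\le Cr^{d-\alpha}.
\]
The point $y-su$ spends a time at most $\min(\tau_r,4r/|u|)$ in the support of $K_r$, and does not meet it unless $y\in\mathcal T_r$. A derivative in $v_1$ falls either on $\Psi$, or on $K_r$, where it costs a factor $\tau_r/r$. Therefore
\[
|b_r|\lesssim r^{1-\alpha}{\bf 1}_{\mathcal T_r},\qquad |\tilde a_r|\lesssim r^{3/5-\alpha}{\bf 1}_{\mathcal T_r},\qquad |\nabla_{v_1}b_r|\lesssim r^{2/5-\alpha}{\bf 1}_{\mathcal T_r}.
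\]
It follows that
\[
\|b_r\|_*+\|\tilde a_r\|_*\lesssim r^{3/10-\beta}=r^{2\beta+3\sigma},\qquad \|\nabla_{v_1}b_r\|_*\lesssim r^\sigma,\qquad
\int|\nabla_{v_1}b_r||y|^{-\alpha}dy\lesssim r^{2/5-2\beta}\le r^{2\sigma}.
\]
We sum over $r$. By \eqref{scales}, $p\varrho^{2\beta+3\sigma}\asymp T^{-5}$ and $\varrho^{2\sigma}\asymp T^{-6}$, which gives \eqref{cor1}. The $L^\infty$ norms are $\lesssim\ell^{2/5-\alpha}$. This gives \eqref{cor2}, because $\ell^\sigma\le CN^{-\eta}$. The last assertion follows from \eqref{mom2}.
\end{proof}

We fix two $C^1$ functions $\Theta$ and $\vartheta$ on $\R$, with derivatives bounded by $1$, such that
\[
\Theta=0\ \text{ on }[-\Lambda,\Lambda],\qquad \Theta(y)\ge\max(|y|-2\Lambda,0),\qquad \vartheta(y)=y\ \text{ on }[-1,1],\qquad|\vartheta|\le2 .
\]
The approximate solution is $G_t=g_tf^{\otimes N}$, where
\begin{equation}\label{defg}
g_t=e^{\Phi_t+\vartheta(Q)},\qquad \Phi_t=-\int_0^tq_s(t,\cdot)\,ds-\int_0^T\Theta\big(q_s(t,\cdot)\big)\,ds .
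\end{equation}
The penalty $\Theta$ ensures that $\Phi_t\le2\Lambda T$, hence $g_t\le e^p$. It creates almost no error, because it is a function of the almost conserved quantities $q_s$. We do not know yet that $G_t$ has mass close to $1$, and we set $M_t=1+\E g_t$.

\begin{lemma}[Properties of the weight]\label{weight}
We have $\E|g_0-1|\lesssim T^{-5}$. For $t\in[0,T]$ and $Y\ge0$,
\begin{align}
\E[g_tY]&\le CM_t\|Y\|_p,\label{w1}\\
\E[g_tY]&\le CM_t\,\E Y\quad\text{if $Y$ depends on at most $N^{1/4}$ particles.}\label{w2}
\end{align}
More precisely, there is a negligible $\delta$ such that for $n\le N^{1/4}$,
\begin{equation}\label{w3}
\sup_{z_1,\dots,z_n}\big|\E[e^{\Phi_t}\,|\,z_1,\dots,z_n]-\E e^{\Phi_t}\big|\le\delta M_t .
\end{equation}
\end{lemma}

\begin{proof}
\step1{The initial error}
Write $q_s(0,\cdot)=N^{-1}\Sigma h+N^{-1}\sum_ih(z_i,z_i)$, where $h$ is the kernel given by \eqref{defq}. It has mean zero in each position variable, so $\pi h=h$. By Plancherel's identity, \eqref{lin1} and \eqref{Kfourier}, $\|h\|_*\lesssim T^2\varrho^{-\beta}$, and $N^{-1}\|h\|_{L^\infty}$ is negligible. On the diagonal $z_1=z_2$, the product of the two free transport terms of \eqref{duhamel} contributes $\Kf(0)\cdot\zeta^2\psi=0$. Each of the other terms carries a factor $|\widehat K(k)|$, so $|h(z,z)|\lesssim T^2\varrho^{-2\beta}$ by \eqref{Kfourier}.

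Thus \eqref{mom2} gives $\|q_s(0,\cdot)\|_j\lesssim\Lambda/T$ for each fixed even $j$. Since $\Theta(y)\le\Lambda^{1-j}|y|^j$, we get $\E|\Phi_0|\lesssim\Lambda T^{1-j}$, which is at most $T^{-5}$ for large $j$. As $\Phi_0\le0$, we have $|g_0-1|\le C(|\Phi_0|+|Q|)$, and we conclude by Lemma \ref{cor}.

\step2{Change of measure}
For any $g$ with $0\le g\le e^p$, H\"older's inequality gives
\begin{equation}\label{holder}
\E[gY]\le\|g\|_{p/(p-1)}\|Y\|_p\le e\,(1+\E g)\|Y\|_p .
\end{equation}
This proves \eqref{w1}.

Now fix $z_1,\dots,z_n$. Define $\Phi'$ like $\Phi_t$, but omit the first $n$ particles from the sums $\xi$. Then $\Phi'\le2\Lambda T$, and $\Phi'$ does not depend on $z_1,\dots,z_n$. Each factor $\xi(\varphi)$ in \eqref{defq} changes by at most $N^{-1/4}\|\varphi\|_{L^\infty}$. By \eqref{mom2}, \eqref{lin1} and \eqref{Kfourier}, the $L^p$ norm of $\Phi_t-\Phi'$ in the variables $z_{n+1},\dots,z_N$ is bounded by a negligible $\delta'$.

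Set $X=\E[e^{\Phi_t}|z_1,\dots,z_n]$ and $X'=\E e^{\Phi'}$. From $|e^a-e^{a'}|\le(e^a+e^{a'})|a-a'|$ and \eqref{holder} we obtain $|X-X'|\le e\delta'(2+X+X')$. Hence $|X-X'|\le C\delta'(1+X')$. Averaging over $z_1,\dots,z_n$ gives the same bound for $|\E e^{\Phi_t}-X'|$, and \eqref{w3} follows. Since $g_t$ is symmetric and $e^{-2}\le g_te^{-\Phi_t}\le e^2$, this implies \eqref{w2}.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}

The main point is the consistency estimate
\begin{equation}\label{consist}
\|(\partial_t+\cL)G_t\|_{L^1}\lesssim T^{-5}M_t,\qquad 0\le t\le T .
\end{equation}
Set $\dot q_s=(\partial_t+\cL)q_s$. By \eqref{source}, \eqref{defg} and the identity $q_t(t,\cdot)=U^{\rm far}$,
\begin{equation}\label{error}
\begin{split}
(\partial_t+\cL)G_t=G_t\Big\{&U^{\rm rem}+\big(1-\vartheta'(Q)\big)U^{\rm mid}-\int_0^T\big({\bf 1}_{s\le t}+\Theta'(q_s)\big)\dot q_s\,ds\\
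&+\vartheta'(Q)\big(\cL Q+U^{\rm mid}\big)\Big\}.
\end{split}
\end{equation}
We estimate these four terms in Steps 1 to 3.

\step1{The truncation errors}
We apply \eqref{w2} to each pair of particles. By \eqref{rem} and \eqref{Kbounds},
\begin{equation}\label{S}
\E\big[g_t(|U^{\rm rem}|+S)\big]\le CN^{-\eta}M_t .
\end{equation}
The second term of \eqref{error} vanishes unless $|Q|>1$, and $|U^{\rm mid}|\le N^3$. By Lemma \ref{cor},
\[
\E[g_t{\bf 1}_{|Q|>1}]\le(e\|Q\|_p)^p\le2^{-p}.
\]
This term is therefore smaller than any power of $N$.

\step2{The long range part}
Let $\varphi_k$ and $\varphi'_k$ be the two test functions in \eqref{defq}. Then
\[
\dot q_s=\sum_{k\ne0}\hKf(k)\cdot\big(R(\varphi_k)\xi(\varphi'_k)+\xi(\varphi_k)R(\varphi'_k)\big).
\]
By \eqref{lin1}, both functions are $\lesssim T$, and their velocity gradients are $\lesssim\la k\ra T^2$. We split $R=R_1+R_2$ as in Lemma \ref{stat}. With $R_1$ we use the bound \eqref{mom2} on $\|\xi\|_{2p}$ and then \eqref{w1}. With $R_2$ we use the trivial bound $|\xi(\varphi)|\le2\sqrt N\|\varphi\|_{L^\infty}$ and then \eqref{S}. Summing over $k$ with \eqref{Kfourier}, we find
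\[
\E[g_t|\dot q_s|]\lesssim T^3\varrho^{-\alpha-1}\big(p^{5/2}N^{-1/5}+N^{-\eta}\big)M_t .
\]
The third term of \eqref{error} thus contributes a negligible multiple of $M_t$.

\step3{The short range part}
Let $w(z_1,z_2,z_3)=\nabla_{v_1}b(z_1,z_2)\cdot K_*(x_1-x_3)$. By \eqref{hom} and the symmetry of $b$,
\begin{equation}\label{LQ}
\begin{split}
\cL Q+U^{\rm mid}={}&\frac1N\Sigma\tilde a+\frac2{N^2}\Sigma\,\nabla_{v_1}b(z_1,z_2)\cdot K^N(x_1-x_2)\\
&+\frac2{N^2}\Sigma\,\nabla_{v_1}b(z_1,z_2)\cdot\Kn(x_1-x_3)+\frac2{N^2}\Sigma w .
\end{split}
\end{equation}
The first term contributes $\lesssim T^{-5}M_t$, by Lemma \ref{cor} and \eqref{w1}. In the next two terms we take absolute values and use \eqref{w2} and \eqref{cor1}. They contribute $\lesssim T^{-6}M_t$ and $\lesssim N\|\Kn\|_{L^1}M_t\le CN^{-\eta}M_t$ respectively.

For the last term, note that $\E_2w=\E_3w=0$. Hence $\Sigma w=\Sigma\pi w+(N-2)\Sigma\bar w$, where, after an integration by parts in $v_1$,
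\[
\bar w(z_2,z_3)=\E_1w=-\int b(z_1,z_2)\,K_*(x_1-x_3)\cdot\nabla f(v_1)\,dz_1 .
\]
We have $\pi\bar w=\bar w$. Since $\|K_*\|_{L^1}\le C$, Young's inequality gives $\|\bar w\|_*\le C\|b\|_*$ and $\|\bar w\|_{L^\infty}\le C\|b\|_{L^\infty}$. As for $Q$, we deduce $\|N^{-1}\Sigma\bar w\|_p\lesssim T^{-5}$.

Finally we apply \eqref{mom0} to $w$. Set $B_2=\|\nabla_{v_1}b\|_*$ and $B_\infty=\|\nabla_{v_1}b\|_{L^\infty}$. Then
\[
\big\|\E_{J^c}w^2\big\|_{L^\infty}^{1/2}\le
\begin{cases}
B_2\|K_*\|_{L^2}&\text{if }|J|\le1,\\
B_\infty\|K_*\|_{L^2}&\text{if }J=\{1,2\},\\
B_2\|K_*\|_{L^\infty}&\text{if }J=\{1,3\}\text{ or }\{2,3\},\\
B_\infty\|K_*\|_{L^\infty}&\text{if }J=\{1,2,3\}.
\end{cases}
\]
By \eqref{Kbounds} and Lemma \ref{cor}, the first line is $\lesssim N^{3/10}$ and the next two are $\lesssim N^{13/10}$. The last one is
\[
\lesssim N^{2+2\eta}\ell^{2/5-4\beta}=N^{2+2\eta}\ell^{4\sigma}\le CN^{2-2\eta}.
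\]
Therefore $\|N^{-2}\Sigma\pi w\|_p\lesssim p^3(N^{-1/5}+N^{-2\eta})$, which is negligible. With \eqref{w1}, this completes the proof of \eqref{consist}.

\step4{Comparison with the true law}
Let $Z(t)$ be the flow of $\cL$, and let $F_t$ be the density of $Z(t)$, so that $F_t(Z(t))=f^{\otimes N}(Z(0))$. Set
\[
\mathcal E(t)=\E|g_0-1|+\int_0^t\|(\partial_s+\cL)G_s\|_{L^1}\,ds .
\]
We differentiate $G_s(Z(s))$ in $s$ and use the conservation of volume. This gives
\begin{equation}\label{path}
\int\sup_{0\le s\le t}\big|G_s(Z(s))-f^{\otimes N}(Z(0))\big|\,dZ(0)\le\mathcal E(t).
\end{equation}
In particular $\|G_t-F_t\|_{L^1}\le\mathcal E(t)$, and so $M_t\le2+\mathcal E(t)$. By Lemma \ref{weight} and \eqref{consist}, we have $\mathcal E(0)\le T^{-4}$ and $\mathcal E'\le T^{-4}(2+\mathcal E)$. Hence for $t\le T$,
\begin{equation}\label{TV}
\|G_t-F_t\|_{L^1}\le\mathcal E(T)\le CT^{-3},\qquad M_t\le3 .
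\end{equation}

Let $\Omega'$ be the event that $G_t(Z(t))\ge\frac12f^{\otimes N}(Z(0))$ for all $t\le T$. By \eqref{path}, $\PP(\Omega')\ge1-CT^{-3}$. A change of variables shows that for all $Y\ge0$ and $t\le T$,
\begin{equation}\label{dom}
\E\big[{\bf 1}_{\Omega'}Y(Z(t))\big]\le2\,\E[g_tY].
\end{equation}

\step5{Removal of the regularization and conclusion}
Let $Y=\Sigma\chi_{2N^{-4}}(x_1-x_2)$. Then $Y\ge1$ as soon as two particles are within distance $2N^{-4}$. We have $\E Y\le CN^{2-4d}$ and, by \eqref{w2}, $\E[g_t|\cL Y|]\le CN^{6-4d}\le CN^{-2}$. By \eqref{dom},
\[
\E\Big[{\bf 1}_{\Omega'}\sup_{t\le T}Y(Z(t))\Big]\le CTN^{-2}.
\]
Hence there is an event $\Omega\subset\Omega'$, with $\PP(\Omega)\ge1-CT^{-3}$, on which all distances stay above $2N^{-4}$ up to time $T$. On $\Omega$, the curve $Z(t)$ is the solution of \eqref{newton}. This proves the first assertion of the proposition.

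By \eqref{w1} and Lemma \ref{cor}, $\|G_t-e^{\Phi_t}f^{\otimes N}\|_{L^1}\le C\E[g_t|Q|]\le T^{-4}$. Together with \eqref{TV}, this shows that $F_{N,N}(t)$ is within $CT^{-3}$ of $e^{\Phi_t}f^{\otimes N}$ in $L^1$, and that $|\E e^{\Phi_t}-1|\le CT^{-3}$. We take the marginal of order $n$ and use \eqref{w3}. This gives \eqref{chaos}. \qed

\section{The mean field limit and its fluctuations}

We now prove Theorem \ref{th}, with the exponent $c$ and the event $\Omega$ constructed above.

\subsection{Reduction to the linearized flow}

By \eqref{dom}, \eqref{w1}, \eqref{S} and Lemma \ref{stat}, for all $s\le T$ and all $\varphi$ as in that lemma,
\begin{equation}\label{Rbound}
\E\big[{\bf 1}_\Omega|R(\varphi)(Z(s))|\big]\le C\big(p^2N^{-1/5}+N^{-1/2}\big)\|\nabla_v\varphi\|_{L^\infty}.
\end{equation}
Write $\varphi_t=e^{tA}\varphi$. Differentiating $\xi_s(\varphi_{t-s})$ in $s$, we get on $\Omega$
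\begin{equation}\label{fluct}
\xi_t(\varphi)-\xi_0(\varphi_t)=\int_0^tR(\varphi_{t-s})(Z(s))\,ds .
\end{equation}

\subsection{Proof of Theorem \ref{th}}

\step1{Proof of \eqref{clt}}
Let $\varphi\in C_c^\infty$. The Fourier modes in $x$ of $\varphi$ and of $A\varphi$ decay rapidly in $W^{2,\infty}(\R^d)$. Since $\partial_t\varphi_t=e^{tA}A\varphi$, Lemma \ref{lin} gives, for $t\ge0$,
\begin{equation}\label{phit}
\|\varphi_t\|_{L^\infty}+\|\partial_t\varphi_t\|_{L^\infty}\le C,\qquad \|\nabla_v\varphi_t\|_{L^\infty}+\|\nabla_v\partial_t\varphi_t\|_{L^\infty}\le C\la t\ra^2 .
\end{equation}
By \eqref{fluct} and the linearity of $R$,
\[
\sup_{t\le T}|\xi_t(\varphi)-\xi_0(\varphi_t)|\le\int_0^T\Big(|R(\varphi)|+\int_0^T|R(\partial_\tau\varphi_\tau)|\,d\tau\Big)(Z(s))\,ds .
\]
By \eqref{Rbound} and \eqref{phit}, the expectation of the right hand side on $\Omega$ is negligible. Markov's inequality gives \eqref{clt} outside an event of probability $CT^{-3}$.

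\step2{Proof of \eqref{lln}}
For each $t$, $\xi_0(\varphi_t)$ is a normalized sum of independent centered variables which are bounded uniformly in $t$. By Hoeffding's inequality, $|\xi_0(\varphi_t)|\le C\sqrt{\log N}$ outside an event of probability $N^{-3}$. We apply this at the times $t\in N^{-1}\Z\cap[0,T]$. By \eqref{phit}, the map $t\mapsto\xi_0(\varphi_t)$ is $C\sqrt N$-Lipschitz, so the bound extends to all of $[0,T]$. Together with \eqref{clt}, this proves \eqref{lln}.

\step3{The fluctuation spectrum}
Take $\varphi=e_k$, that is $\phi=1$ in \eqref{duhamel}. By \eqref{Rbound}, \eqref{fluct} and \eqref{lin1}, the difference $\xi_{t_N}(e_k)-\xi_0(e_k\phi_{t_N})$ tends to $0$ in probability. Here $\gamma_0=\Gamma_k$, and $\gamma\in L^1(\R_+)$ by Lemma \ref{lin}. Taking the Laplace transform of \eqref{volterra}, we obtain
\[
e^{-itk\cdot v}\phi_t(v)=1+\int_0^te^{-isk\cdot v}\gamma(s)\,ds\longrightarrow\frac1{D(k,ik\cdot v)}\qquad\text{as }t\to\infty,
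\]
uniformly in $v$. Up to an error which tends to $0$ in $L^2(\PP)$, the variable $\xi_0(e_k\phi_{t_N})$ therefore equals
\[
\frac1{\sqrt N}\sum_{j=1}^N\frac{e^{ik\cdot(x_j(0)+t_Nv_j(0))}}{D(k,ik\cdot v_j(0))}.
\]
The summands are independent and bounded. Their common law does not depend on $N$ and is invariant under rotations of $\mathbb C$, because $x_j(0)$ is uniform and independent of $v_j(0)$. Their variance is \eqref{rostoker}, and the central limit theorem concludes the proof. \qed

\end{document}
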